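\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$ \underline{#1}\ }

\begin{document}
\title[Small Gevrey solutions of the Prandtl system]{Global existence, blow-up and lifespan for the Prandtl system with small Gevrey data}
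\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that arbitrarily small analytic data with zero vertical mean can blow up for the 2-D Prandtl system. The global existence theorems of Paicu--Zhang and Wang--Wang--Zhang therefore fail as stated, and we prove a replacement. In any dimension, every small Gevrey 2 datum with polynomial decay has a unique correction of its first vertical moment that yields a small global solution decaying at the optimal rate $t^{-2}$. Without correction, data of size $\e$ in the Gevrey class $\sigma\in[1,2]$ have lifespan at least $\exp(c\e^{-1/\sigma})$. This is sharp for $\sigma=1$. For periodic data and every $\sigma$, it is the exact time scale on which the Gevrey estimate holds.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of small solutions to the Prandtl system with trivial outer flow:
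\begin{equation}\label{P}
\left\{\begin{aligned}
&\pa_tu+u\cdot\nabla u+v\pa_yu-\pa_y^2u=0,\qquad (t,x,y)\in\R_+\times\Omega\times\R_+,\\
&\dv u+\pa_yv=0,\\
&(u,v)|_{y=0}=0,\qquad \lim_{y\to\infty}u=0.
\end{aligned}\right.
\end{equation}
Here $\Omega$ is $\R^d$ or $\T^d$, the tangential velocity $u$ takes values in $\R^d$, and $\nabla$ and $\dv$ act in $x$. The 2-D and 3-D systems correspond to $d=1$ and $d=2$.

The term $v\pa_yu$ loses one tangential derivative. For monotone flows the loss can be removed; see \cite{OS}, and \cite{JLY} for a recent global theory. For general flows, local solutions were constructed for analytic data by Sammartino and Caflisch \cite{SC}, and for Gevrey 2 data by Dietert and G\'erard-Varet \cite{DG} and, in 3-D, by Li, Masmoudi and Yang \cite{LMY}. The index $2$ matches the linear instability of G\'erard-Varet and Dormy \cite{GD}; see also \cite{DK}. Certain large data blow up \cite{EE,KVW,CGIM}.

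For analytic data of size $\e$, Zhang and Zhang \cite{ZZ} obtained the lifespan $\e^{-4/3}$. Ignatova and Vicol \cite{IV} improved it to $\exp(\e^{-1}/\log\e^{-1})$, and Lin and Zhang \cite{LZ} reached the same bound in 3-D. For Gevrey 2 data in 3-D, Pan and Xu \cite{PX} obtained $c_M\e^{-M}$ for every $M$. In 2-D, global existence was asserted for all small data with Gaussian decay in $y$ and $\int_0^\infty u_0\,dy=0$, by Paicu and Zhang \cite[Theorem 1.1]{PZ} in the analytic class and by Wang, Wang and Zhang \cite[Theorem 1.1]{WWZ} in the Gevrey 2 class. (We refer to the arXiv versions.)

Both proofs use that $\int_0^\infty u\,dy$ vanishes at all times. However, \eqref{P} gives
\[
\pa_t\int_0^\infty u\,dy+\pa_x\int_0^\infty u^2\,dy=-\pa_yu|_{y=0},
\]
so this condition is not propagated. Our first result shows that the gap cannot be filled. Let $d=1$ and $I=(-1,1)$. We say that a distributional solution on $[0,T)$ has \emph{finite energy} if, for all $T'<T$,
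\[
(1+y)u\in L^\infty\bigl(0,T';L^2_y(H^3(I))\bigr),\qquad \pa_yu\in L^2\bigl(0,T';L^2_y(H^3(I))\bigr).
\]

\begin{thm}\label{th1}
Let $d=1$, and let $u$ be a finite energy solution of \eqref{P} on $[0,T)$ with datum $u_0$. Suppose that $u_0(0,\cdot)=0$, and that $q_0=-\pa_xu_0(0,\cdot)$ satisfies
\[
q_0\not\equiv0,\qquad yq_0\in L^1(\R_+),\qquad M:=\int_0^\infty yq_0\,dy\ge0 .
\]
Then $T<\infty$. If $M>0$, then $T\le\tau_0e^{C/M}$, where $C$ is absolute and $\tau_0$ does not change when $u_0$ is multiplied by a positive constant.
\end{thm}

For example, take $h\in C_c^\infty(0,\infty)$ with $\int h=0$ and $\int yh=1$. For small $\e>0$ the datum
\begin{equation}\label{ex}
u_0(x,y)=-\e\,xe^{-x^2}h(y)
\end{equation}
satisfies all the hypotheses of \cite[Theorem 1.1]{WWZ}, and of \cite[Theorem 1.1]{PZ} with zero outer flow. The solutions described in those theorems have finite energy, but here $T\le \tau_0e^{C/\e}$. \emph{So both theorems are false as stated.}

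The quantity that governs the dynamics is the first moment
\[
m(u)=\int_0^\infty yu\,dy,
\]
which the Dirichlet heat flow conserves. Assuming $m(u_0)=0$ is not enough, because Theorem \ref{th1} allows $M=0$. The correct condition is nonlinear, and we need some notation to state it. Let $1\le\sigma\le2$ and $p=1/\sigma$. Write $\w t=1+t$ for times, $\w\xi=(1+|\xi|^2)^{1/2}$ for other variables, and $z=y/\w t^{1/2}$. Put
\[
|g|_{r,s}=\|e^{r\w D^p}\w D^sg\|_{L^2(\Omega)},\qquad
[h]^{(k)}_{t,r}=\sum_{j\le k}\sup_{y>0}\,\w t^{j/2}\w z^5|\pa_y^jh(\cdot,y)|_{r,0},\qquad [h]_{t,r}=[h]^{(2)}_{t,r}.
\]
Let $\cG_\delta$ be the space of real $h$ with $h|_{y=0}=0$ and $[h]_{0,\delta}<\infty$. A \emph{Gevrey solution} is a solution for which, on each compact time interval, $[u(t)]_{t,r}$ is bounded for some $r>0$ and $p=\frac12$. Such solutions are determined by their data (Lemma \ref{uniq}).

Fix $h_0\in C_c^\infty(1,2)$ with $\int yh_0=1$ and $\int h_0=\int y^3h_0=0$. For a function $\mu=\mu(x)$ define
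\[
(\cC\mu)(\cdot,y)=\w D^{-20}h_0\bigl(y\w D^{-10}\bigr)\mu,\qquad\text{so that}\quad m(\cC\mu)=\mu .
\]
Finally, set $c_p=(3/2)^p-(1/2)^p$. Then $c_{1/2}<0.52$, and $\frac12<c_p<1$ for $\frac12\le p<1$. Our main existence result is the following.

\begin{thm}\label{th2}
Let $d\ge1$, $1<\sigma\le2$ and $c_p\delta<\delta'<\delta$. There are $\e_0,\gamma_1,C>0$ such that to each $u_0\in\cG_\delta$ with $\e:=[u_0]_{0,\delta}\le\e_0$ corresponds a function $\mu(u_0)$ of $x$ with these properties.
\begin{itemize}
\item[(1)] The map $u_0\mapsto\mu(u_0)$ is Lipschitz for the norm $|\cdot|_{\delta',30}$, and
\[
|\mu(u_0)+m(u_0)|_{\delta',30}\le C\e^2.
\]
\item[(2)] The datum $u_0+\cC\mu(u_0)$ generates a global Gevrey solution. For all $t\geq 0$,
\begin{equation}\label{decay}
[u(t)]_{t,\delta'}\le C\e\w t^{-2},\qquad \Bigl\|\int_0^\infty y^3\bigl(u(t)-u_0\bigr)dy\Bigr\|_{L^2(\Omega)}\le C\e^2 .
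\end{equation}
\item[(3)] Let $|\mu|_{\delta',30}<\infty$. The datum $u_0+\cC\mu$ generates a global solution with $[u(t)]_{t,\delta'}\le\gamma_1\w t^{-2}$ if and only if $\mu=\mu(u_0)$. In particular, $u_0$ itself does so if and only if $\mu(u_0)=0$.
\end{itemize}
\end{thm}

For data that are not corrected, we determine the time scale.

\begin{thm}\label{th3}
Let $d\ge1$, $1\le\sigma\le2$ and $0<\delta'<\delta$. There are $\e_0,c,C>0$ such that every $u_0\in\cG_\delta$ with $[u_0]_{0,\delta}\le\e\le\e_0$ generates a Gevrey solution with
\[
[u(t)]_{t,\delta'}\le C\e\w t^{-1}\qquad\text{for}\quad 0\le t\le\exp(c\e^{-1/\sigma}).
\]
\end{thm}

\begin{thm}\label{th4}
Let $\Omega=\T=\R/2\pi\Z$, $1\le\sigma\le2$ and $\delta,\delta'>0$. There are $R,C>0$ such that, for all large integers $k$ and $\e=R/k$, the datum
\[
u_0=\e\bigl(1+e^{-\delta k^p}\cos kx\bigr)ye^{-y^2/4}
\]
satisfies $[u_0]_{0,\delta}\le C\e$, but has no solution with $[u(t)]_{t,\delta'}\le\w t^{-1}$ on $[0,\exp(C\e^{-1/\sigma})]$.
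\end{thm}

\begin{rmk}
\begin{itemize}
\item[(1)] Theorem \ref{th2} needs neither Gaussian decay nor zero mean, and it covers the 3-D system. By interpolation, the data of \cite{WWZ} belong to $\cG_{\delta/6}$. The bound \eqref{decay} gives $\|u(t)\|_{L^2}\lesssim\e\w t^{-7/4}$, whereas the rate asserted in \cite{WWZ} is $\w t^{-(5-\eta)/4}$. Our rate is optimal. Indeed, if $\|\int y^3u_0\,dy\|_{L^2}>C\e^2$, then the third moment stays away from zero. The region $z>Z$ contributes only $O(\e/Z)$ to it, so the Cauchy--Schwarz inequality gives $\|u(t)\|_{L^2}\ge c(u_0)\w t^{-7/4}$.

\item[(2)] Theorem \ref{th3} removes the logarithm from the bounds of \cite{IV,LZ} for \eqref{P}, and replaces the $\e^{-M}$ of \cite{PX} by $\exp(c\e^{-1/2})$. By \eqref{ex}, the lifespan $\exp(c/\e)$ for analytic data is sharp.

\item[(3)] Two points are left open. For $\sigma>1$, Theorem \ref{th4} shows that the estimate of Theorem \ref{th3} breaks down, and only in the periodic case. It does not show that a singularity forms at that time. Also, $\cC\mu$ decays faster than any power of $y$, but we do not know whether a correction with Gaussian decay exists.

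\item[(4)] The proof of Theorem \ref{th1} combines the trace equation of E and Engquist \cite{EE}, a weighted Hardy inequality as in Kukavica, Vicol and Wang \cite{KVW}, and the critical test function method of Ikeda and Sobajima \cite{IS}. See \cite{To} for zero-mass data in the semilinear heat equation. The auxiliary unknowns of Section \ref{S4} are paradifferential versions of those in \cite{DG,LMY}. Paralinearizing, and prescribing the decay of the radius in advance, are ideas from \cite{WWZ}. Theorem \ref{th2} is a Lyapunov--Perron construction, in the spirit of Gallay and Wayne \cite{GW}. The long-wave expansion behind Theorem \ref{th4} is modelled on Yih's for falling films \cite{Yih}.
\end{itemize}
\end{rmk}

We close with some conventions. We write $a\lesssim b$ for $a\le Cb$. In Sections \ref{S2}--\ref{S6}, constants depend only on $d,p,\delta,\delta'$ and $h_0$ unless we say otherwise. On $\T^d$, integrals over frequencies are sums. A function is \emph{band-limited} if its spectrum in $x$ lies in a fixed ball.

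\section{Preliminary}\label{S2}

In Sections \ref{S2}--\ref{S5} we assume $\frac12\le p<1$ and $c_p\delta<\delta'<\delta$, and we put $|a|_*=|a|_{\delta',-3}$.

\subsection{Paraproduct estimates}
Take a smooth $\chi_0:\R\to[0,1]$ with $\chi_0(s)+\chi_0(-s)=1$ and $\chi_0(s)=0$ for $s\le-\log2$. Let $\chi(\zeta,\eta)=\chi_0(\log(\w\eta/\w\zeta))$, and define
\[
\widehat{T_ag}(\xi)=(2\pi)^{-d}\int\chi(\xi-\eta,\eta)\,\hat a(\xi-\eta)\hat g(\eta)\,d\eta,\qquad\text{so that}\quad ag=T_ag+T_ga .
\]
Let $J_n=\jmath(D/n)$, where $\jmath\in C_c^\infty$ is even, $0\le\jmath\le1$, and $\jmath=1$ near $0$. Set $J_\infty=1$. For $n<\infty$, the function $T_aJ_ng$ has spectrum in $\{|\xi|\le Cn\}$.

\begin{lem}\label{para}
Let $0\le r\le\delta$ and $|s|\le40$, and let $a,b$ be real. Then
\begin{gather*}
|T_ag|_{r,s}\lesssim|a|_*|g|_{r,s},\qquad |\re(T_a\pa_ig,g)_{r,s}|\lesssim|a|_*|g|^2_{r,s+p/2},\\
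|[T_a,T_b]g|_{r,s}+|[T_a\pa_i,T_b]g|_{r,s}\lesssim|a|_*|b|_*|g|_{r,s}.
\end{gather*}
The same holds, uniformly in $n\ge1$, if each paraproduct is composed on the right with $J_n$.
\end{lem}

\begin{proof}
Let $\chi_n(\zeta,\eta)=\chi(\zeta,\eta)\jmath(\eta/n)$ and $W(\xi)=e^{r\w\xi^p}\w\xi^s$. Below, $\varpi(\zeta)$ denotes any weight of the form $C\w\zeta^Ne^{c_p\delta\w\zeta^p}$. Since $c_p\delta<\delta'$, we have $\|\varpi\hat a\|_{L^1}\lesssim|a|_*$.

On the support of $\chi_n$ we have $\w\zeta\le2\w\eta$. Concavity then gives $\w{\eta+\zeta}^p\le\w\eta^p+c_p\w\zeta^p$. Moreover, $|\log W(\eta+\zeta)-\log W(\eta)|\lesssim\w\zeta^2\w\eta^{p-1}$. Hence, on this support,
\begin{equation}\label{W}
\frac{W(\eta+\zeta)}{W(\eta)}\le\varpi(\zeta),\qquad \Bigl|\frac{W(\eta+\zeta)}{W(\eta)}-1\Bigr|\le\varpi(\zeta)\w\eta^{p-1}.
\end{equation}
The first estimate now follows from Young's inequality.

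Since $|\nabla_\eta\chi_n|\lesssim\w\eta^{-1}$, the function $\eta\chi_n$ is uniformly Lipschitz in $\eta$, and
\[
\w\eta\,|\chi_n(\zeta,\eta+\zeta')-\chi_n(\zeta,\eta)|\lesssim|\zeta'|.
\]
Put $\zeta=\xi-\eta$. Up to a constant, $2\re(T_aJ_n\pa_ig,g)_{r,s}$ is the quadratic form in $W\hat g$ with kernel
\[
i\hat a(\zeta)\Bigl(\eta_i\chi_n(\zeta,\eta)\frac{W(\xi)}{W(\eta)}-\xi_i\chi_n(\zeta,\xi)\frac{W(\eta)}{W(\xi)}\Bigr).
\]
By \eqref{W} and the Lipschitz bound, this kernel is at most $\varpi(\zeta)|\hat a(\zeta)|\w\xi^{p/2}\w\eta^{p/2}$ in modulus. This proves the second estimate.

The commutator $[T_aJ_n\pa_i,T_bJ_n]$ has the trilinear symbol
\[
i(\eta+\zeta')_i\chi_n(\zeta,\eta+\zeta')\chi_n(\zeta',\eta)-i\eta_i\chi_n(\zeta',\eta+\zeta)\chi_n(\zeta,\eta)=O(|\zeta|+|\zeta'|).
\]
On its support, two applications of \eqref{W} give $W(\eta+\zeta+\zeta')\le\varpi(\zeta)\varpi(\zeta')W(\eta)$, and Young's inequality applies again. The bound for $[T_a,T_b]$ follows from the first estimate.
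\end{proof}

For a vector field $w$ let $v_w=-\int_0^y\dv w\,dy'$. Define
\[
Q(a,w)=T_a\cdot\nabla w+T_{v_a}\pa_yw+T_{\nabla a}w+T_{\pa_ya}v_w,\qquad Q_n(a,w)=Q(a,J_nw),
\]
where $T_{\nabla a}w=\sum_iT_{\pa_ia}w_i$. Then $Q(u,u)=u\cdot\nabla u+v\pa_yu$. If $a$ and $w$ vanish at $y=0$, so does $Q(a,w)$.

For $L\ge1$ put $\|g\|_{r,s;L}=\|e^{-y/L}|g|_{r,s}\|_{L^2_y}$. If $f|_{y=0}=0$, then $e^{-y/L}|f(y)|_{r,s}\le\sqrt y\,\|\pa_yf\|_{r,s;L}$. Therefore
\begin{equation}\label{hardy}
\|\w z^{-2}f\|_{r,s;L}\lesssim\w t^{1/2}\|\pa_yf\|_{r,s;L}.
\end{equation}
Lemma \ref{para} and \eqref{hardy} give, for $0\le r\le\delta$,
\begin{align}
[\w D^{-1}Q_n(a,w)]^{(1)}_{t,r}&\lesssim[a]_{t,\delta'}[w]_{t,r},\label{Q1}\\
\|Q(a,w)\|_{r,s-1;L}&\lesssim[a]_{t,\delta'}\bigl(\|w\|_{r,s;L}+\w t^{1/2}\|\pa_yw\|_{r,s;L}\bigr).\label{Q2}
\end{align}

\subsection{The heat flow on the half-line}
Let $S(t)$ be the Dirichlet heat semigroup in $y$, and let
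\[
\cD_t(y)=\frac{y\,e^{-y^2/4\w t}}{2\sqrt\pi\,\w t^{3/2}},\qquad \beta(t,t')=1+\Bigl(\frac{\w{t'}}{t-t'}\Bigr)^{1/2}.
\]
Then $S(t-t')\cD_{t'}=\cD_t$ and $m(\cD_t)=1$. For $h$ with values in a Hilbert space, we define $[h]^{(k)}_t$ like $[h]^{(k)}_{t,r}$, using the norm of that space.

\begin{lem}\label{heat}
Let $h(0)=0$, $0\le t'<t$ and $k\in\{0,1,2\}$, and put $\tilde h=S(t-t')h-m(h)\cD_t$. Then
\[
[\tilde h]^{(k)}_t\lesssim\frac{\w{t'}^2}{\w t^2}[h]^{(k)}_{t'},\qquad [\tilde h]^{(2)}_t\lesssim\frac{\w{t'}^2}{\w t^2}\beta(t,t')[h]^{(1)}_{t'} .
\]
The same bounds hold for $S(t-t')h$ with $\w{t'}/\w t$ in place of its square. The weight $\w z^5$ may be replaced by $\w z^{9/2}$.
\end{lem}

\begin{proof}
We use the weight $\w z^q$ with $q\in\{\frac92,5\}$. By scaling we may take $t'=0$. After subtracting $m(h)\cD_0$, we may assume $m(h)=0$. Extend $h$ as an odd function, so that $S(t)h=K_t*h$ with $K_t$ the heat kernel. For $t\le1$ the bounds follow by placing at most one derivative on $K_t$.

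Let $t\ge1$ and $|h|\le\w y^{-q}$. The moments of $h$ of orders $0,1,2$ vanish, so
\[
\pa_y^jS(t)h(y)=\int_\R\Bigl(K_t^{(j)}(y-y')-\sum_{i\le2}\frac{(-y')^i}{i!}K_t^{(j+i)}(y)\Bigr)h(y')\,dy'.
\]
Let $\ell=(t+y^2)^{1/2}$. For $|y'|\le\ell/4$ the bracket is $O(|y'|^3t^{-2-j/2}\w z^{-q})$, and $|y'|^3h$ is integrable. For $|y'|>\ell/4$, the first term contributes $O(t^{-j/2}\ell^{-q})$, and the $i$-th term of the sum contributes $O(t^{-(1+i+j)/2}\w z^{-q}\ell^{\,i+1-q})$. All these are $O(t^{-2-j/2}\w z^{-q})$.

The bounds for $S(t-t')h$ follow from $|m(h)|\lesssim\w{t'}[h]^{(0)}_{t'}$ and $[\cD_t]^{(2)}_t\lesssim\w t^{-1}$.
\end{proof}

\section{Outline and proof of Theorems \ref{th2} and \ref{th3}}\label{S3}

The correction $\mu$ depends on the whole future of the solution. It therefore has only the final Gevrey radius $\delta'$, although it must be added at time zero, where the radius $\delta$ is needed. The operator $\cC$ resolves this by placing frequency $\xi$ at height $\w\xi^{10}$. We use the larger radius only in norms with the decreasing weight $e^{-y/L}$, which hardly see $\cC\mu$.

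\subsection{Choice of the radii and norms}
Let $\theta=(\delta-\delta')/2$. We treat two cases together. They involve a small parameter $\gamma\le1$ and, in the second case, a large parameter $A$.
\begin{itemize}
\item[(G)] For Theorem \ref{th2}: $\kappa=1$, $T=\infty$, and
\[
\rho(t)=\delta',\qquad r(t)=\delta'+2\theta\w t^{-p/200},\qquad \Gamma(L)=\exp\bigl(\delta(\delta L)^{p/9}\bigr).
\]
\item[(L)] For Theorem \ref{th3}: $\kappa=0$, $\log\w T=\theta/(A\gamma^p)$, and
\[
r(t)=\delta-A\gamma^p\log\w t,\qquad\rho(t)=r(t)-\theta,\qquad\Gamma(L)=1 .
\]
In this case every function called $\mu$ is zero by convention.
\end{itemize}
In both cases $\delta'\le\rho\le r\le\delta$. Let $X$ be the Banach space of real $w$ on $[0,T)$ with $w|_{y=0}=0$ and
\[
\|w\|_X=\sup_{t<T}\,\w t^{1+\kappa}[w(t)]_{t,\rho(t)}<\infty .
\]
For $T_1<\infty$ put
\[
N_{s,L}(w;T_1)=\sup_{t\le T_1}\|w\|_{r(t),s;L}+\Bigl(\int_0^{T_1}\|\pa_yw\|^2_{r(t),s;L}\,dt\Bigr)^{1/2}.
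\]
With $T_L=\min(T,L^2-1)$, and with the constant $K$ of Proposition \ref{high} for $\gamma_0=1$, set
\[
\|w\|_Y=\sup_{L\ge1}\frac{N_{-1,L}(w;T_L)}{L^{2K}\Gamma(L)},\qquad
\|w\|_{Y'}=\sup_{L\ge1}\frac{N_{-3,L}(w;T_L)}{L^{4K+2}\Gamma(L)}\le\|w\|_Y .
\]

In case (G) the corrector satisfies
\begin{equation}\label{corr}
[\cC\mu]_{0,\delta'}\lesssim|\mu|_{\delta',30},\qquad \|\cC\mu\|_{\delta,0;L}\lesssim\Gamma(L)|\mu|_{\delta',0}.
\end{equation}
Indeed, $\w\xi^{10}\le y\le2\w\xi^{10}$ on the support of its symbol, which gives the first bound. For the second, note that $\delta\w\xi^p-\w\xi^{10}/L$ can be positive only if $\w\xi^9\le\delta L$.

\subsection{The key estimates}
Let $\alpha(t)=\gamma\w t^{-\kappa}$. We call a real vector field $a$ \emph{admissible} if $a|_{y=0}=0$ and
\begin{equation}\label{adm}
\w t[a(t)]_{t,\delta'}\le\alpha(t),\qquad \w t^{5/2}\w z^5\,|\pa_y(\pa_t-\pa_y^2)a|_*\le\alpha(t).
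\end{equation}
The first proposition is proved in Section \ref{S4}. It allows a general radius $r$.

\begin{prop}\label{high}
For each $\gamma_0>0$ there is $K\ge1$ with the following property. Let $\gamma\le\gamma_0$, $\kappa\in\{0,1\}$, $1\le n\le\infty$, $-3\le s\le-1$ and $L^2\ge\w{T_1}$. Let $a$ be admissible on $[0,T_1]$, and let $r\in C^1([0,T_1];[\delta',\delta])$ satisfy $r'\le-K\alpha^p/\w t$. Suppose that
\[
(\pa_t-\pa_y^2)w+Q_n(a,w)=F,
\]
where $w$ and $F$ vanish at $y=0$, and $[w]_{t,\delta'}$ and $[\w D^{-1}F]^{(1)}_{t,\delta'}$ are bounded on $[0,T_1]$. Then
\[
N_{s,L}(w;T_1)\le K\w{T_1}^K\Bigl(\|w(0)\|_{r(0),s+1;L}+\int_0^{T_1}\|F\|_{r(t),s+1;L}\,dt\Bigr).
\]
\end{prop}

The hypothesis on $r$ holds in case (G) if $K\gamma^p\le p\theta/100$, and in case (L) if $A\ge4K+7$. We assume these inequalities from now on.

For $a\in X$ and $w\in X\cap Y'$, define $B=B(a,w)$ by
\[
(\pa_t-\pa_y^2)B=-Q(a,w),\qquad B|_{y=0}=0,\qquad B(0)=\cC\mu_B(a,w).
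\]
Here $\mu_B(a,w)=\int_0^\infty m(Q(a,w))\,dt$ in case (G), and $\mu_B=0$ in case (L). The second proposition is proved in Section \ref{S5}.

\begin{prop}\label{low}
With $\nu=C\gamma$ in case (G) and $\nu=CA^{-1/2}$ in case (L), we have
\[
\|B(a,w)\|_X+|\mu_B(a,w)|_{\delta',30}\le\nu\gamma^{-1}\|a\|_X\bigl(\|w\|_X+\|w\|_{Y'}\bigr).
\]
\end{prop}

\subsection{The linear problem}
Let $\cK$ be the set of admissible $a$ with $\|a\|_X\le\gamma$. It is closed in $X$. For $a\in\cK$, $u_0\in\cG_\delta$, $a'\in X$ and $w'\in X\cap Y$, consider the problem
\begin{equation}\label{lin}
(\pa_t-\pa_y^2)w+Q_n(a,w)=-Q(a',w'),\qquad w(0)=u_0+\cC\mu .
\end{equation}
The unknowns are $w\in X$ and $\mu$, with $|\mu|_{\delta',30}<\infty$.

\begin{lem}\label{linear}
There is $C_0$, independent of $A,\gamma,n$, such that if $\nu$ is small, then every solution of \eqref{lin} satisfies
\begin{equation}\label{linest}
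\|w\|_X+|\mu|_{\delta',30}\le C_0\Bigl([u_0]_{0,\delta}+\nu\gamma^{-1}\|a'\|_X\bigl(\|w'\|_X+\|w'\|_Y\bigr)\Bigr).
\end{equation}
If $a'=0$, then there is exactly one solution, and $\|w\|_Y\le C_0[u_0]_{0,\delta}$.
\end{lem}

\begin{proof}
Proposition \ref{high} with $s=-3$, together with \eqref{Q2} and \eqref{corr}, gives
\begin{equation}\label{Yest}
\|w\|_{Y'}\lesssim[u_0]_{0,\delta}+|\mu|_{\delta',30}+\|a'\|_X\|w'\|_Y .
\end{equation}
If $a'=0$, then the choice $s=-1$ gives the same bound for $\|w\|_Y$.

Let $u_{\rm f}=S(t)(u_0-\cC m(u_0))$ in case (G), and $u_{\rm f}=S(t)u_0$ in case (L). By Lemma \ref{heat} and \eqref{corr},
\[
\|u_{\rm f}\|_X+|m(u_0)|_{\delta',30}\lesssim[u_0]_{0,\delta}.
\]
In case (G), $w\in X$ forces $m(w(t))\to0$ as $t\to\infty$. Since $m(\pa_y^2w)=0$, integrating the moment of \eqref{lin} in time yields
\begin{equation}\label{mu}
\mu=-m(u_0)+\mu_B(a,J_nw)+\mu_B(a',w').
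\end{equation}
So in both cases $w=u_{\rm f}+B(a,J_nw)+B(a',w')$. Now apply Proposition \ref{low}, insert \eqref{Yest}, and absorb the term $C\nu(\|w\|_X+|\mu|_{\delta',30})$. This proves \eqref{linest}, the bound in $Y$, and uniqueness.

For existence, let first $n<\infty$. Then $\|J_nw\|_Y\le C_n\|w\|_X$, so $\mathcal Bw=B(a,J_nw)$ is a bounded operator on $X$. Suppose that $w-\vartheta\mathcal Bw=h$, with $0\le\vartheta\le1$. Then $w-h$ solves \eqref{lin} with coefficient $\vartheta a$ and with $(u_0,a',w')=(0,\vartheta a,J_nh)$. Hence $\|w\|_X\le C_n\|h\|_X$, uniformly in $\vartheta$. By the method of continuity, $1-\mathcal B$ is invertible, and $(1-\mathcal B)^{-1}u_{\rm f}$ is the desired solution.

The bound \eqref{linest} is uniform in $n$ and the problem is linear. A weak-$*$ limit of these solutions therefore solves \eqref{lin} with $n=\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{th2}, and of Theorem \ref{th3} for $\sigma>1$}
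In Theorem \ref{th3} we may increase $\delta'$ so that $\delta'>c_p\delta$. In case (G), fix $\gamma=\gamma_1$ small and let $\e_0=\gamma_1/C_0$. In case (L), fix $A$ large and let $\gamma=C_0\e$. In both cases we arrange that $4C_0\nu\le1$, and we have $C_0[u_0]_{0,\delta}\le\gamma$.

For $a\in\cK$, let $\Theta a$ be the solution of \eqref{lin} with $n=\infty$ and $a'=0$. Then $\Theta a$ has norm at most $\gamma$ in both $X$ and $Y$. By \eqref{Q1},
\begin{equation}\label{adm2}
\w t^{5/2}\w z^5|\pa_y(\pa_t-\pa_y^2)\Theta a|_*\le C\alpha^2\le\alpha
\end{equation}
for small $\gamma$. So $\Theta$ maps $\cK$ into itself.

The difference $\Theta a_1-\Theta a_2$ solves \eqref{lin} with $a=a_1$, $u_0=0$, $a'=a_1-a_2$ and $w'=\Theta a_2$. By \eqref{linest}, its norm in $X$ is at most $\frac12\|a_1-a_2\|_X$. Thus $\Theta$ has a unique fixed point $u\in\cK$. It solves \eqref{P}, and $\|u\|_X+\|u\|_Y\le2C_0[u_0]_{0,\delta}$. In case (L), this is Theorem \ref{th3}.

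In case (G), let $\mu(u_0)$ be the corresponding $\mu$. The quadratic bound in (1) follows from \eqref{mu} and Proposition \ref{low}. The Lipschitz bound follows by applying \eqref{linest} to the difference of two fixed points. Any solution as in (3) belongs to $\cK$, by the computation \eqref{adm2}. It is then a fixed point of $\Theta$, by uniqueness in Lemma \ref{linear}. This proves (3).

It remains to bound the third moment. We have
\[
\frac d{dt}\int_0^\infty y^3u\,dy=6m(u)-\int_0^\infty y^3Q(u,u)\,dy,\qquad m(u(t))=\int_t^\infty m(Q(u,u))\,dt'.
\]
By \eqref{Q1}, both terms on the right of the first identity are $O(\e^2\w t^{-2})$ in $L^2(\Omega)$. Since $\int y^3\cC\mu\,dy=0$, this completes the proof of \eqref{decay}. \qed

\section{The Gevrey estimate at high frequencies}\label{S4}

\subsection{Proof of Proposition \ref{high}}
In this section constants may also depend on $\gamma_0$. Assume first that $n<\infty$ and that $w$ and $F$ are band-limited. In this part of the proof $r$ may take any values in $[0,\delta]$. We write $T_a$ for $T_aJ_n$, and $\|\cdot\|_s$ for $\|\cdot\|_{r(t),s;L}$. Put
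\[
b=v_a,\qquad\omega=\pa_ya,\qquad P=\pa_t-\pa_y^2+T_a\cdot\nabla+T_b\pa_y .
\]

\step{The auxiliary unknowns.}
Let $f$ solve
\[
Pf=-v_w,\qquad f|_{y=0}=0,\qquad f|_{t=0}=0 .
\]
The source is Lipschitz in $y$ and vanishes at $y=0$, and the tangential operators are bounded. So Duhamel iteration gives a band-limited $f\in L^\infty_tW^{2,\infty}_y(L^2_x)$. Set
\[
\lambda=w-T_\omega f,\qquad U=\pa_yf .
\]
Then $\lambda$ satisfies the Dirichlet condition and $U$ the Neumann condition, with $\lambda(0)=w(0)$ and $U(0)=0$.

The term $T_\omega v_w$ cancels in the equation for $\lambda$:
\begin{align*}
P\lambda&=F-T_{\nabla a}w-[P,T_\omega]f,\\
[P,T_\omega]f&=T_{(\pa_t-\pa_y^2)\omega}f-2T_{\pa_y\omega}U+[T_a\cdot\nabla,T_\omega]f+T_bT_{\pa_y\omega}f+[T_b,T_\omega]U .
\end{align*}
Differentiating the equation for $f$ in $y$ gives $PU+T_\omega\cdot\nabla f-T_{\dv a}U=\dv w$. Since $\dv w=\dv\lambda+T_\omega\cdot\nabla f+T_{\dv\omega}f$, there is a second cancellation:
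\[
PU=\dv\lambda+T_{\dv\omega}f+T_{\dv a}U .
\]

\step{The source terms.}
By \eqref{adm}, we have $|b|_*\lesssim\alpha\w t^{-1/2}$ and
\[
|a|_*+|\nabla a|_*+\w t^{\frac12}(|\omega|_*+|\nabla\omega|_*)+\w t|\pa_y\omega|_*+\w t^{\frac32}|(\pa_t-\pa_y^2)\omega|_*\lesssim\frac{\alpha}{\w t\w z^{5}} .
\]
Put $V=\sqrt\alpha\,U/\w t$. For $|s'|\le4$, Lemma \ref{para} and \eqref{hardy} give
\begin{gather}
\|w-\lambda\|_{s'}+\w t^{1/2}\|\pa_y(w-\lambda)\|_{s'}\lesssim\sqrt\alpha\,\|V\|_{s'},\label{back}\\
\|P\lambda-F\|_{s'}\lesssim\frac{\sqrt\alpha}{\w t}\bigl(\|\lambda\|_{s'}+\|V\|_{s'}\bigr),\qquad
\Bigl\|PV-\frac{\sqrt\alpha}{\w t}\dv\lambda\Bigr\|_{s'}\lesssim\frac{\|V\|_{s'}}{\w t}.\label{src}
\end{gather}

\step{The energy estimate.}
Let $g$ be $\lambda$ or $V$. We integrate by parts in $y$, and use $L^{-2}\le\w t^{-1}$, the bound on $b$, and Lemma \ref{para}. This gives
\[
\re(Pg,g)_{s'}\ge\frac12\frac d{dt}\|g\|_{s'}^2+\Bigl(-r'-\frac{C\alpha}{\w t}\Bigr)\|g\|_{s'+p/2}^2+\frac12\|\pa_yg\|_{s'}^2-\frac C{\w t}\|g\|_{s'}^2 .
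\]
Apply this to $\lambda$ with $s'=s+\frac12$, and to $V$ with $s'=s$. Let $\cE^2=\|\lambda\|^2_{s+1/2}+\|V\|_s^2$. By \eqref{src}, the sum of the two left sides is at most
\[
\|F\|_{s+1/2}\,\cE+\frac C{\w t}\cE^2+\frac{C\sqrt\alpha}{\w t}\bigl(\|\lambda\|^2_{s+3/4}+\|V\|^2_{s+1/4}\bigr).
\]
Since $p\ge\frac12$, we have $(\alpha\w\xi)^{1/2}\le1+\alpha^p\w\xi^p$. Also $\alpha\lesssim\alpha^p$. So for large $K$ the terms containing $-r'\ge K\alpha^p/\w t$ absorb all the losses of derivatives, and
\[
\frac d{dt}\cE^2+\|\pa_y\lambda\|_s^2\le\frac C{\w t}\cE^2+2\|F\|_{s+1}\,\cE .
\]
Gronwall's inequality and \eqref{back} prove the proposition in the band-limited case.

\step{The general case.}
For $k<\infty$ let $k'=\min(n,k)$. Let $w_k$ be the band-limited solution of
\[
(\pa_t-\pa_y^2)w_k+Q_{k'}(a,w_k)=J_kF,\qquad w_k(0)=J_kw(0).
\]
It exists by Duhamel iteration, using Lemma \ref{heat} and \eqref{Q1}. It obeys the desired estimate, uniformly in $k$.

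The function $w_k-J_kw$ is band-limited. It solves the same equation with zero datum and with source $J_kQ_n(a,w)-Q_{k'}(a,J_kw)$. By dominated convergence, this source tends to zero in $L^1_t$ for the norm $\|\cdot\|_{\delta',-1;L}$. Apply the band-limited estimate with $s=-2$ and with the radius $r-2\theta$, which lies in $[0,\delta']$ because $\delta'>\delta/2$. It shows that $w_k\to w$ in the corresponding norm. Fatou's lemma now gives the estimate for $w$. \qed

\subsection{Uniqueness}
\begin{lem}\label{uniq}
Two Gevrey solutions with the same datum coincide.
\end{lem}

\begin{proof}
Take $p=\frac12$. Let $\delta$ be a common radius of $u_1$ and $u_2$ on a compact time interval, and let $\delta'=3\delta/4$. By \eqref{Q1}, $u_1$ is admissible on this interval with $\kappa=0$ and some $\gamma$. The difference $w=u_1-u_2$ solves
\[
(\pa_t-\pa_y^2)w+Q(u_1,w)=-Q(w,u_2).
\]
Take $L=2$, $r=\delta-K\gamma^pt$ and $T_1$ small. Lemma \ref{para} and \eqref{hardy} give
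\[
\|Q(w,u_2)\|_{r,-1;L}\le C(u_2)\bigl(\|w\|_{r,-2;L}+\|\pa_yw\|_{r,-2;L}\bigr).
\]
Proposition \ref{high} then yields $N_{-2,L}(w;T_1)\le C\sqrt{T_1}\,N_{-2,L}(w;T_1)$. So $w=0$ on a short interval, and we repeat the argument.
\end{proof}

\section{The decay estimates}\label{S5}

Throughout this section, $\cN=\|w\|_X+\|w\|_{Y'}$.

\subsection{Gain of tangential derivatives}
The next lemma says that a tangential derivative costs only a factor $\Lambda$, with no loss of radius. Define
\[
\Lambda(t,y)=\w t^{1/16}\w z^{1/8}\ \text{ in case (G)},\qquad \Lambda(t,y)=\gamma^{-1}\w z\ \text{ in case (L)}.
\]

\begin{lem}\label{gain}
For $j\in\{0,1\}$ and $0\le s\le31$,
\[
|\pa_y^jw(t,y)|_{\rho(t),s}\lesssim\Lambda^s\w t^{-1-\kappa-j/2}\w z^{-5}\cN .
\]
\end{lem}

\begin{proof}
Fix $(t,y)$ and put $L=\w t^{1/2}\w z$, so that $t\le T_L$. The frequencies $\w\xi\le\Lambda$ are controlled by $\|w\|_X$. For $k=2^i\Lambda$ with $i\ge0$, let $w_k$ be the part of $w$ with $k<\w\xi\le2k$.

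On an interval $I=[y,y+\ell]$ with $\ell\le1$, Taylor's formula gives
\[
|h(y)|+|h'(y)|\lesssim\ell^{-3/2}\|h\|_{L^2(I)}+\ell\|h''\|_{L^\infty(I)}.
\]
Take $\ell=k^{-32}$. Since $e^{(y+1)/L}\le e^2$, we obtain
\[
|\pa_y^jw_k(t,y)|_{\rho,s}\lesssim k^{82}e^{-(r-\rho)k^p}L^{4K+2}\Gamma(L)\|w\|_{Y'}+k^{-1}\w t^{-2-\kappa}\w z^{-5}\|w\|_X .
\]
We have $L^{-5}=\w t^{-5/2}\w z^{-5}$. So the sum over $i$ obeys the desired bound, provided that
\begin{equation}\label{abs}
k^{83}L^{4K+7}\Gamma(L)e^{-(r-\rho)k^p}\lesssim1\qquad\text{for }k\ge\Lambda .
\end{equation}

In case (G), $L\le k^8$ and $\w t\le k^{16}$. Hence $(r-\rho)k^p\ge2\theta k^{0.92p}$, while $\log\Gamma(L)\lesssim k^{8p/9}$. Since $0.92>8/9$, \eqref{abs} holds.

In case (L), $\w z\le k$ and $\log\w t\le\theta k^p/A$. Since $A\ge4K+7$, we get $L^{4K+7}\le k^{4K+7}e^{\theta k^p/2}$. As $r-\rho=\theta$, \eqref{abs} holds again.
\end{proof}

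\subsection{Proof of Proposition \ref{low}}
Normalize $\|a\|_X=\cN=1$, and write $Q=Q(a,w)$.

In $Q$ and $\pa_yQ$, tangential derivatives fall only on $w$ and $\pa_yw$, and such terms always carry a coefficient that decays like $\w z^{-5}$. The terms with coefficient $v_a$ involve no tangential derivative of $w$. Moreover $\Lambda(t,y)\le\Lambda(t,0)\w z$, so Lemma \ref{gain} gives $|v_w|_{\rho,0}\lesssim\Lambda(t,0)\w t^{-1/2-\kappa}$. By Lemmas \ref{para} and \ref{gain}, it follows that
\begin{equation}\label{Q3}
[Q(t)]^{(1)}_{t,\rho(t)}\lesssim\Lambda(t,0)\w t^{-2-2\kappa}.
\end{equation}

\step{Case (L).}
For $t'<t$ put $\varsigma=\log(\w t/\w{t'})$. Then $\rho(t')-\rho(t)=A\gamma^p\varsigma$, so
\[
|g|_{\rho(t),0}\lesssim\gamma^{-1}(A\varsigma)^{-\sigma}|g|_{\rho(t'),-1}.
\]
Combining this with \eqref{Q1} and \eqref{Q3} gives
\[
[Q(t')]^{(1)}_{t',\rho(t)}\lesssim\gamma^{-1}\w{t'}^{-2}\min\bigl(1,(A\varsigma)^{-\sigma}\bigr).
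\]
Since $\beta(t,t')\le1+\varsigma^{-1/2}$ and $\sigma>1$, Lemma \ref{heat} yields
\[
\w t[B(t)]_{t,\rho(t)}\lesssim\gamma^{-1}\int_0^\infty\min\bigl(1,(A\varsigma)^{-\sigma}\bigr)(1+\varsigma^{-1/2})\,d\varsigma\lesssim\gamma^{-1}A^{-1/2}.
\]

\step{Case (G).}
Integration by parts in $y$ gives
\[
m(Q)=\int_0^\infty\Bigl(y\bigl(T_a\cdot\nabla w+T_{\nabla a}w+T_{\dv a}w+T_{\pa_ya}v_w\bigr)-T_{v_a}w\Bigr)dy .
\]
Lemma \ref{gain} with $s=31$ shows that $|w|_{\delta',31}\lesssim\w t^{-1/16}\w z^{-9/8}$. This is integrable in $y$, so $|v_w|_{\delta',30}\lesssim\w t^{7/16}$. We also have
\[
|a|_*+|\nabla a|_*+\w t^{1/2}|\pa_ya|_*\lesssim\w t^{-2}\w z^{-5},\qquad|v_a|_*\lesssim\w t^{-3/2}.
\]
Therefore $|m(Q)|_{\delta',30}\lesssim\w t^{-17/16}$, and $|\mu_B|_{\delta',30}\lesssim1$.

By the definition of $\mu_B$,
\begin{equation}\label{LP}
\begin{split}
B(t)={}&\bigl(S(t)\cC\mu_B-\mu_B\cD_t\bigr)-\int_0^t\bigl(S(t-t')Q(t')-m(Q(t'))\cD_t\bigr)dt'\\
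&+\cD_t\int_t^\infty m(Q(t'))\,dt'.
\end{split}
\end{equation}
By \eqref{Q3}, we have $[Q]^{(1)}_{t,\delta'}\lesssim\w t^{-63/16}$ and $|m(Q)|_{\delta',0}\lesssim\w t^{-47/16}$. Lemma \ref{heat} and \eqref{corr} now give
\[
\w t^2[B(t)]_{t,\delta'}\lesssim1+\int_0^t\w{t'}^{-31/16}\beta(t,t')\,dt'+\w t^{-15/16}\lesssim1 .
\]
This completes the proof. \qed

\begin{rmk}
In Theorem \ref{th2}(3), any integrable rate leads to the same condition. Suppose that a solution satisfies $[u(t)]_{t,\delta''}\le\gamma\w t^{-1-\kappa}$ for some $\delta''>\delta'$, $0<\kappa<1$ and $\gamma\le 1$. Then $m(u(t))\to0$, so \eqref{LP} holds for $u$, with $u(0)$ in place of $\cC\mu_B$ and $m(u(0))$ in place of $\mu_B$. By \eqref{Q1} and Lemma \ref{heat}, at any smaller radius the exponent $\kappa$ improves to $\min(1,3\kappa/2)$. After finitely many steps, $[u(t)]_{t,\delta'}\le C(\kappa,\delta'')\gamma\w t^{-2}$.
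\end{rmk}

\section{The analytic estimates}\label{S6}

We prove Theorem \ref{th3} for $\sigma=1$. Take $\rho$ and $T$ as in case (L) with $p=1$, and assume $A\gamma\le1$. For $k\in\Z^d$, let $\Pi_k$ be the spectral projection on $k+[0,1)^d$. Using the norm of $L^2(\Omega)$ in the brackets, put
\[
W_j(w;k)=\sup_{t\le T}\w t\,e^{\rho(t)\w k}[\Pi_kw(t)]^{(j)}_t,\qquad \|w\|_Z=\sum_k\bigl(\w kW_1(w;k)+W_2(w;k)\bigr).
\]
By Lemma \ref{heat} and $\rho(0)<\delta$, we have $\|S(t)u_0\|_Z\le C_0\e$. Set $\gamma=2C_0\e$.

Let $N(a,w)=a\cdot\nabla w+v_a\pa_yw$. Bernstein's inequality gives
\[
[N(\Pi_ka,\Pi_lw)]^{(1)}_t\lesssim\w l[\Pi_ka]^{(1)}_t[\Pi_lw]^{(1)}_t+\w k[\Pi_ka]^{(1)}_t[\Pi_lw]^{(2)}_t,
\]
and this term has spectrum within a bounded distance of $k+l$. Hence the numbers $F_k=\sup_t\w t^2e^{\rho(t)\w k}[\Pi_kN(a,w)]^{(1)}_t$ satisfy $\sum_kF_k\lesssim\|a\|_Z\|w\|_Z$.

Let $B(a,w)=-\int_0^tS(t-t')N(a,w)\,dt'$. Lemma \ref{heat} and the substitution $\varsigma=\log(\w t/\w{t'})$ give
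\begin{align*}
W_1(B;k)&\lesssim F_k\int_0^\infty e^{-A\gamma\w k\varsigma}d\varsigma=\frac{F_k}{A\gamma\w k},\\
W_2(B;k)&\lesssim F_k\int_0^\infty e^{-A\gamma\varsigma}(1+\varsigma^{-1/2})\,d\varsigma\lesssim\frac{F_k}{A\gamma}.
\end{align*}
Thus $\|B(a,w)\|_Z\le C(A\gamma)^{-1}\|a\|_Z\|w\|_Z$. For a fixed large $A$, the map $u\mapsto S(t)u_0+B(u,u)$ is a contraction of the ball $\|u\|_Z\le\gamma$. Since $\w t[u(t)]_{t,\delta'}\lesssim\|u\|_Z$, the theorem follows. \qed

\section{The proof of Theorem \ref{th1}}

\step{The trace equation.}
Let $q=-\pa_xu(t,0,y)$ and $V=v(t,0,y)=\int_0^yq\,dy'$. On compact time intervals, $V$ is bounded and $q\in L^\infty_tL^2_y\cap L^2_tH^1_0$. The trace $g=u(t,0,y)$ solves
\[
\pa_tg-\pa_y^2g+V\pa_yg-qg=0,\qquad g|_{t=0}=0 .
\]
Hence $\frac d{dt}\|g\|_{L^2}^2\le(\|V\|_{L^\infty}^2+2\|q\|_{L^\infty})\|g\|_{L^2}^2$, and so $g=0$. Differentiating \eqref{P} in $x$ at $x=0$ now gives
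\begin{equation}\label{trace}
\pa_tq-\pa_y^2q=2q^2-\pa_y(Vq),\qquad q|_{y=0}=0 .
\end{equation}

\step{A Hardy inequality.}
Let $\psi(y)=y(1+y^2)^{-3/2}$ and $k(y)=y/(1+y^2)$. Then
\[
\psi''=\frac{6y^3-9y}{(1+y^2)^{7/2}},\qquad(\psi k)'+\psi k^2=\frac{2y-2y^3}{(1+y^2)^{7/2}}\le-\frac13\psi'',\qquad|\psi''|\le9\psi .
\]
Expanding $\int\psi(q-kV)^2\ge0$ and integrating by parts gives $\int\psi''V^2\le3\int\psi q^2$. Since $\int\psi'Vq=-\frac12\int\psi''V^2$, we obtain
\begin{equation}\label{coer}
\int_0^\infty\bigl(2\psi q^2+\psi'Vq\bigr)dy\ge\frac12\int_0^\infty\psi q^2\,dy .
\end{equation}
By scaling, the same holds for $\Psi_\tau(y)=\sqrt\tau\,\psi(y/\sqrt\tau)=y(1+y^2/\tau)^{-3/2}$.

\step{The test function.}
For $\tau<T$, put $\varphi=(1-t/\tau)_+^2\Psi_\tau(y)$, and let
\[
\mathcal I(\tau)=\iint\varphi q^2\,dy\,dt,\qquad M_\tau=\int_0^\infty\Psi_\tau q_0\,dy .
\]
Testing \eqref{trace} with $\varphi$ and using \eqref{coer}, we find
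\[
M_\tau+\frac12\mathcal I(\tau)\le\iint|q|\,|\pa_t\varphi+\pa_y^2\varphi|\,dy\,dt .
\]
With $s=t/\tau\le1$ and $\eta=y/\sqrt\tau$, direct computation gives
\[
|\pa_t\varphi+\pa_y^2\varphi|\le11\tau^{-1/2}(1-s)\psi(\eta),\qquad
\tau\pa_\tau\varphi\ge\tau^{1/2}(1-s)\psi(\eta)\Bigl(s+\frac{\eta^2}{1+\eta^2}\Bigr).
\]
Therefore
\[
\iint_{t<\tau}\frac{|\pa_t\varphi+\pa_y^2\varphi|^2}{\tau\pa_\tau\varphi}\,dy\,dt\le121\int_0^\infty\psi(\eta)\log(2+\eta^{-2})\,d\eta=:C_*<\infty .
\]
The Cauchy--Schwarz inequality now yields
\begin{equation}\label{ode}
M_\tau+\frac12\mathcal I(\tau)\le\bigl(C_*\tau\,\mathcal I'(\tau)\bigr)^{1/2},\qquad0<\tau<T .
\end{equation}

By dominated convergence, $M_\tau\to M$ as $\tau\to\infty$. If $M>0$, choose $\tau_0$ so that $M_\tau\ge M/2$ for $\tau\ge\tau_0$. Then $(M+\mathcal I)^2\le4C_*\tau\mathcal I'$ on $(\tau_0,T)$, and integration gives $\log(T/\tau_0)\le4C_*/M$.

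Suppose finally that $M=0$ and $T=\infty$. The function $\mathcal I$ is nondecreasing. It is positive, because $q$ is continuous in time with values in $L^2$ and $q_0\not\equiv0$. So $M_\tau\ge-\mathcal I/4$ for large $\tau$, and \eqref{ode} gives $\mathcal I^2\le16C_*\tau\mathcal I'$. This is impossible on a half-line. \qed

\section{The proof of Theorem \ref{th4}}

Let $\tau=\log\w t$ and $u=\w t^{-1}U(\tau,x,z)$. Then
\[
\pa_\tau U=\cL U-U\pa_xU+\pa_zU\int_0^z\pa_xU\,dz',\qquad\cL=\pa_z^2+\frac z2\pa_z+1 .
\]
Put $E=e^{-z^2/4}$ and $\phi=zE$, so that $\cL\phi=0$ and $m(\phi)=2\sqrt\pi$. Define
\[
\Pi h=\frac{m(h)}{m(\phi)}\phi,\qquad \cA h=\phi h-\phi'\int_0^zh\,dz'.
\]
For scalar functions write $[h]_j=[h]^{(j)}_0$. In these variables Lemma \ref{heat} gives
\begin{equation}\label{semi}
[(e^{\tau\cL}-\Pi)h]_2\lesssim e^{-\tau}(1+\tau^{-1/2})[h]_1 .
\end{equation}

\subsection{Long-wave instability of the profile $\phi$}
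Let $\mathcal Y$ be the space of continuous complex $h$ with $h(0)=0$ and $\w z^{9/2}h\to0$ at infinity, with the weighted supremum norm. On $\mathcal Y$, $e^{\tau\cL}$ is a strongly continuous semigroup, and $\|e^{\tau\cL}-\Pi\|\lesssim e^{-\tau}$ by Lemma \ref{heat}. So $0$ is an isolated simple eigenvalue of $\cL$.

The operator $\cA$ is bounded on $\mathcal Y$. By analytic perturbation theory \cite[Chapter VII]{Ka}, for small $R$ the operator $\cL-iR\cA$ has a simple eigenvalue $\lambda(R)$, with an eigenfunction and a left eigenfunctional $\ell_R\in\mathcal Y^*$. All three are analytic in $R$, and at $R=0$ they equal $0$, $\phi$ and $m$.

\begin{lem}\label{unst}
For all small real $R\ne0$, we have $\re\lambda(R)>0$.
\end{lem}

\begin{proof}
Write $\lambda=-ic_1R+c_2R^2+O(R^3)$, and expand the eigenfunction as $\phi+iRw_1+O(R^2)$. The first two orders give
\[
c_1m(\phi)=m(\cA\phi),\qquad\cL w_1=(\cA-c_1)\phi,\qquad c_2m(\phi)=m((\cA-c_1)w_1).
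\]
Direct computation shows that $m(\cA h)=\int(2z^2+2)Eh\,dz$. Hence $c_1=3/\sqrt\pi$, and
\[
\cL w_1=Eg_1,\qquad c_2m(\phi)=\int_0^\infty w_1g_2\,dz,
\]
where
\[
g_1=2E-2+z^2-c_1z,\qquad g_2=(2z^2+2)E-c_1z .
\]

Let $F_i(z)=\int_0^z\phi g_i\,dz'$. The choice of $c_1$ means that $F_1(\infty)=F_2(\infty)=0$. The function $g_1$ is strictly convex, with $g_1(0)=0$ and $g_1'(0)<0$. So it changes sign once, from negative to positive, and $F_1<0$ on $(0,\infty)$. The function $g_2/z$ decreases strictly from $+\infty$ to $-c_1$, because its derivative is $(1-z^2-2z^{-2})E<0$. So $F_2>0$ on $(0,\infty)$.

Write $w_1=\phi\omega$. Then $z\cL w_1=(z^2E\omega')'$, and hence $z^2E\omega'=F_1$. Since $F_2=O(zE)$ and $w_1\to0$ at infinity, integration by parts gives
\[
c_2m(\phi)=\int_0^\infty\omega F_2'\,dz=-\int_0^\infty\frac{F_1F_2}{z^2E}\,dz>0 .\qedhere
\]
\end{proof}

\subsection{The nonlinear argument}
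The bound $[u_0]_{0,\delta}\le C\e$ is immediate. Fix an integer $N$ with $\delta'N^p\ge2\delta$. Then fix $R>0$ with $NR$ smaller than an absolute constant, and put
\[
b=\frac12\min\Bigl(1,\min_{1\le n\le N}\re\lambda(nR)\Bigr)>0,\qquad\zeta=\e e^{-\delta k^p},\qquad\tau_*=\frac1b\log\frac1\zeta .
\]
Then $\tau_*\le C\e^{-p}$. Suppose that a solution satisfies $[u(t)]_{t,\delta'}\le\w t^{-1}$ for $\tau\le\tau_*$. We derive a contradiction for large $k$. Below, $o(1)$ refers to $k\to\infty$.

By Lemma \ref{uniq}, $U$ has period $2\pi/k$ in $x$. Write $U=\e\phi+\sum_{n\in\Z}U_ne^{inkx}$. Then $U_{-n}=\overline{U_n}$, and $[U_n]_2\lesssim e^{-\delta'|nk|^p}$ for $n\ne0$. Since $k\e=R$,
\[
\pa_\tau U_n=(\cL-inR\cA)U_n+G_n,\qquad[G_n]_1\lesssim\sum_{l\ne0}|l|k\,[U_l]_2[U_{n-l}]_2 .
\]
In particular $[G_0]_1\lesssim ke^{-2\delta'k^p}$. As $U_0(0)=0$, \eqref{semi} gives $[U_0]_2\le e^{-\delta'k^p}$ on $[0,\tau_*]$ for large $k$. Define the finite quantity
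\[
\cE=\sup_{\tau\le\tau_*}\ \max_{1\le n\le N}\frac{[U_n(\tau)]_2}{\zeta e^{b\tau}} .
\]

Let $1\le n\le N$. In the bound for $G_n$, the terms with $|l|\le N$ contribute $O(ke^{-\delta'k^p})\cE\zeta e^{b\tau}$. The remaining terms contribute $O(ke^{-2\delta k^p})=o(1)\zeta$. Thus
\[
[G_n]_1\le o(1)(\cE+1)\zeta e^{b\tau}.
\]
The scalar $\beta_n=\ell_{nR}(U_n)$ solves $\beta_n'=\lambda(nR)\beta_n+\ell_{nR}(G_n)$, and $\beta_n(\tau_*)=o(1)$. We integrate backward from $\tau_*$, using $\re\lambda(nR)\ge2b$ and $\zeta e^{b\tau_*}=1$. This gives
\[
|\beta_n(\tau)|\le o(1)(\cE+1)\zeta e^{b\tau}.
\]
On the other hand, $(1-\Pi)U_n(0)=0$. Integrating forward with \eqref{semi} gives
\[
[(1-\Pi)U_n(\tau)]_2\le\bigl(CNR\,\cE+o(1)(\cE+1)\bigr)\zeta e^{b\tau},
\]
with $C$ absolute. Since $\ell_{nR}$ is close to $m$, we also have $[U_n]_2\le C(|\beta_n|+[(1-\Pi)U_n]_2)$, again with $C$ absolute.

By the choice of $R$, these three bounds imply $\cE\le\frac12\cE+o(1)(\cE+1)$, so $\cE=o(1)$. But $U_1(0)=\zeta\phi/2$ gives $\cE\ge[\phi]_2/2$. This contradiction proves the theorem. \qed

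\end{document}
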